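# Multicommodity Flow in Matrix Multiplication Time

Claude

*Autonomous unpublished manuscript*

**Abstract.** We compute $(1+\varepsilon)$-approximate maximum concurrent flows and maximum multicommodity flows in $n^{\omega+\delta}\,\mathrm{poly}(1/\varepsilon)$ time, for every fixed $\delta>0$. The graph may be directed or undirected, with polynomially bounded capacities, and all $n(n-1)$ vertex pairs may be commodities. For dense graphs with many commodities, the best previous bound was cubic in $n$. In directed graphs, a smaller exponent than $\omega$ would give a faster algorithm for triangle detection or high-dimensional orthogonal vectors.

## 1. Introduction

Let $G$ be a directed or undirected graph with $n\ge2$ vertices and $m$ edges, without loops or parallel edges, and with integer capacities $c_e\in[1,U]$. A *flow* assigns nonnegative weights to walks between distinct vertices. It is *feasible* if the total load on each edge is at most its capacity. Its *throughput* $z_{st}$ is the total weight of its walks from $s$ to $t$. A vector $z$ is *routable* if it is the throughput of a feasible flow.

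We are given $k$ ordered pairs $(s,t)$, the commodities, with integer weights $d_{st}\in[1,U]$. Over routable vectors $z$,

* *maximum concurrent flow* maximizes $\min z_{st}/d_{st}$;
* *maximum multicommodity flow* maximizes $\sum d_{st}z_{st}$.

### Previous results

Chen and Ye [CY] solved an $\ell_{q,p}$-norm relaxation of concurrent flow in $m^{1+o(1)}k^2\log(1/\varepsilon)$ time, and asked for a better dependence on $k$. For the two problems above, the best known $(1+\varepsilon)$-approximations on general graphs are as follows (see also the recent table in [Kol]).

| Work | Time | Scope |
|---|---|---|
| Mądry [Mad] | $\tilde O((m+k)n/\varepsilon^2)$ | concurrent flow |
| Mądry [Mad] | $\tilde O(mn/\varepsilon^2)$ | maximum multicommodity flow |
| Sherman [She] | $\tilde O(mk/\varepsilon)$ | concurrent flow, undirected |
| Chen, Graur, Sidford [CGS] | $m^{1+o(1)}k/\varepsilon$ | both |

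For concurrent flow, $k$ in the last two rows can be taken to be the number of distinct sources. Still, every bound is at least cubic on dense graphs with all-pairs demands.

Faster algorithms were known for undirected graphs with a large constant approximation factor [HHLRS], and for expanders with few commodities and small total demand [LS]. To my knowledge, no truly subcubic $(1+\varepsilon)$-approximation has appeared, even for the optimal value alone.

### The new result

Let $\omega$ be the matrix multiplication exponent in characteristic zero. Put $L=\log(nU)$ and $\Lambda=L/\varepsilon$. We fix $\delta\in(0,1]$, and all hidden constants, including exponents, may depend on $\delta$.

**Theorem 1.** For $0<\varepsilon\le 1/2$ and any set of commodities, a randomized algorithm running in time
$$n^{\omega+\delta}\Lambda^{O(1)}$$
computes a routable vector $z$ that, with high probability, has any chosen one of the following properties.

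1. It is a $(1+\varepsilon)$-approximate maximum concurrent flow.
2. It is a $(1+\varepsilon)$-approximate maximum multicommodity flow.
3. It is approximately proportionally fair: $\sum d_{st}z^*_{st}/z_{st}\le(1+\varepsilon)\sum d_{st}$ for every routable $z^*$. Here each commodity is assumed to have a path.

The algorithm also outputs a feasible flow with throughput $z$, as a data structure of size $n^{2+\delta}\Lambda^{O(1)}$. Given $(s,t)$, the structure samples an $s$–$t$ walk with probability proportional to its flow, in expected time $n^{1+\delta}\Lambda^{O(1)}$.

For fixed $\varepsilon$ and polynomially bounded $U$, the time is $O(n^{2.372})$ by [ADVXXZ]. With the bound $\omega\le 9/4$ from the preprint [OAI], it is $O(n^{2.251})$. An implicit output is needed, since a table of edge flows for every source already has $mn$ entries. The polynomial in $1/\varepsilon$ is large, and the theorem gives no improvement when $mn\le n^\omega$.

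**The exponent.** Given a graph $H$, take three copies of its vertex set and direct the edges of $H$ from each copy to the next. Let the edges of $H$ also define commodities from the first copy to the third. The maximum multicommodity flow is positive exactly when $H$ has a triangle.

Similarly, given two sets of $N$ vectors in $\{0,1\}^N$, connect the first set to the second through $N$ coordinate vertices, and take all $N^2$ pairs as commodities. The concurrent flow is zero exactly when some pair is orthogonal.

No $O(N^{\omega-\Omega(1)})$ algorithm is known for either problem. So in directed graphs, the exponent in Theorem 1 cannot be lowered without a breakthrough, for any approximation factor.

Section 6 adds a short observation about the high-accuracy question of [CY]: undirected concurrent flow with three commodities is already as hard as linear programming.

### Method and credits

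We order the vertices so that flow paths rarely move backward across any position (Section 4). If the order is cut into $b$ blocks, each path consists of $h=\tilde O(b)$ pieces. Each piece is an edge between blocks or a subpath inside one block. Sums over all $h$-piece routes are computed by matrix multiplication (Section 3), and the blocks are handled recursively.

The main difficulty is to coordinate the blocks with few recursive calls. With $h^2$ calls per block, the recursion would give only $n^3$. We show that approximately fair allocations compose with $\tilde O(h)$ calls, with no width parameter and almost no loss of accuracy (Section 2). For fixed $\varepsilon$, this gives the recurrence
$$\mathrm{Time}(n)=\tilde O(b^2)\,\mathrm{Time}(n/b)+\mathrm{poly}(b)\,n^{\omega+\delta}.$$

Like [CY], we reduce a coupled objective to a few separable ones. Our separable objective is $\sum v_i\log z_i$. The other ideas we draw on are these.

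* Our inner loop uses the telescoping argument of Cohen, Cousins, Lee and Yang [CCLY].
* Our outer loop is inspired by proportional response [WZ] and universal portfolios [Cov].
* Summing over short walks to compute flows goes back to [Coh, AKR].
* The ordering adapts directed expander hierarchies [BBST, BBLST], the cut-matching game [KRV, Lou] and flow shortening [KS]. Related reductions to acyclic graphs appear in [HJS].

We use three algorithms as black boxes.

* Two $N\times N$ matrices of $B$-bit integers can be multiplied in $N^{\omega+\delta}\mathrm{poly}(B)$ time.
* An integral maximum flow and a minimum cut can be found deterministically in $m^{1+o(1)}L^{O(1)}$ time [vdB+].
* The endpoints and weights of a path decomposition of an integral single-commodity flow can be found in $mL^{O(1)}$ time, using dynamic trees [ST].

## 2. Fair allocations compose

Products and quotients of vectors are coordinatewise, and $|v|=\sum_i v_i$.

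Let $I$ be a finite set of *items*. A *packing set* is a nonempty compact convex set $Q\subseteq\mathbb R^I_{\ge0}$ such that $0\le z'\le z\in Q$ implies $z'\in Q$. For prices $y\ge0$, put
$$\|y\|_Q=\max_{z\in Q}\langle y,z\rangle .$$
This function of $y$ is convex and monotone.

An **$\alpha$-oracle** for $Q$ takes positive budgets $v\in\mathbb R^I_{>0}$ and returns a positive $z\in Q$ with
$$\|v/z\|_Q\le\alpha|v|.$$
The condition is invariant under scaling $v$. Given $\alpha$-oracles for several packing sets, applying them separately gives an $\alpha$-oracle for their Cartesian product.

Now suppose there are finitely many *users* $k$, each with its own nonempty finite family $\Pi_k$ of *bundles*. One unit of bundle $\pi$ consumes a nonzero vector $a_\pi\in\mathbb R^I_{\ge0}$. Its price is $y(\pi)=\langle y,a_\pi\rangle$. For bundle amounts $x\ge0$, define
$$Ax=\sum_\pi x_\pi a_\pi,\qquad \tau(x)_k=\sum_{\pi\in\Pi_k}x_\pi .$$
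The *composite set*
$$Q'=\{\tau(x):x\ge0,\ Ax\in Q\}$$
is again a packing set. We will construct an oracle for it.

Let $0<\eta\le1/4$ and $\gamma=1+\eta$. Let $w>0$ be the users' budgets, normalized so that $|w|=1$. For positive price vectors $p,y$ and an integer $t\ge0$, define
$$Z_k(p,t)=\sum_{\pi\in\Pi_k}p(\pi)^{-t},\qquad
x_\pi(p,t,y)=\frac{w_k\,p(\pi)^{-t}}{Z_k(p,t)\;y(\pi)}\quad(\pi\in\Pi_k).\tag{1}$$
Thus each user divides its budget in proportion to $p(\pi)^{-t}$, and buys at prices $y$.

An **evaluation** at $(p,t,y)$ returns $A\hat x$ and $\tau(\hat x)$ for some $\hat x$ with
$$x(p,t,y)\le\hat x\le\gamma\, x(p,t,y).$$
This is our only access to the bundles.

**Lemma 2 (composition).** Let $S,T$ be positive integers with $\gamma^S\ge2|I|$ and $\gamma^T\ge\max_k|\Pi_k|$. An $\alpha\gamma^5$-oracle for $Q'$ can be implemented with $ST$ calls to an $\alpha$-oracle for $Q$ and $(S+1)T$ evaluations. Its answer is $\tau(x^{\rm out})$, where
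$$Ax^{\rm out}\le\text{the average of the $ST$ oracle answers}.\tag{2}$$

**Algorithm.** Set $p_0=\mathbf 1$. For $t=0,\dots,T-1$, perform the following steps.

1. Set $v^1=\mathbf 1/|I|$. For $s=1,\dots,S$:
   * call the oracle on $v^s$ to obtain $z^s$, and put $y^s=v^s/z^s$;
   * evaluate at $(p_t,t,y^s)$ to obtain $A\hat x$;
   * let $v^{s+1}$ be $y^s\cdot A\hat x$, with each coordinate rounded up to a positive multiple of $\eta/|I|$.
2. Put $q_t=\frac1S\sum_s y^s$. Evaluate at $(p_t,t,q_t)$, and call the underlying vector $\hat x^t$.
3. Put $p_{t+1}=(t\,p_t+q_t)/(t+1)$.

Return $\tau(x^{\rm out})$, where $x^{\rm out}=\frac1{\gamma^2T}\sum_t\hat x^t$.

**Proof.** *Prices.* By (1), $\langle y,Ax(p,t,y)\rangle=1$. Hence every $v^s$ satisfies $|v^s|\le\gamma+\eta\le\gamma^2\le2$. The oracle guarantee gives $\|y^s\|_Q\le\alpha\gamma^2$. Since $p_T$ is an average of such vectors,
$$\|p_T\|_Q\le\alpha\gamma^2.\tag{3}$$

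*Feasibility.* Fix $t$, and abbreviate $x(p_t,t,y)$ to $x(y)$. The update gives
$$\frac{v_i^{s+1}}{v_i^s}\ge\frac{(Ax(y^s))_i}{z_i^s}.$$
Multiplying over $s$,
$$\prod_{s=1}^S\frac{(Ax(y^s))_i}{z^s_i}\le\frac{v_i^{S+1}}{v_i^1}\le2|I|\le\gamma^S.\tag{4}$$
The quantity $x_\pi(y)$ is a constant divided by $y(\pi)$. So the AM–GM inequality gives $x_\pi(q_t)\le\prod_s x_\pi(y^s)^{1/S}$. By Hölder's inequality, then (4), then AM–GM again,
$$(Ax(q_t))_i\le\prod_s (Ax(y^s))_i^{1/S}\le\gamma\prod_s(z_i^s)^{1/S}\le\frac\gamma S\sum_s z_i^s .$$
Since $\hat x^t\le\gamma x(q_t)$, averaging over $t$ proves (2). Thus $Ax^{\rm out}\in Q$.

*Fairness.* Fix a user $k$ and write $Z_t=Z_k(p_t,t)$. Weighted AM–GM, applied to Step 3, gives
$$p_{t+1}(\pi)^{t+1}\ge p_t(\pi)^t\,q_t(\pi).$$
Therefore
$$\tau(\hat x^t)_k\ge\frac{w_k}{Z_t}\sum_{\pi\in\Pi_k}\frac{p_t(\pi)^{-t}}{q_t(\pi)}\ge w_k\frac{Z_{t+1}}{Z_t}.$$
Let $\rho_k=\min_{\pi\in\Pi_k}p_T(\pi)$. We have $Z_0=|\Pi_k|\le\gamma^T$ and $Z_T\ge\rho_k^{-T}$. By AM–GM over $t$,
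$$\tau(x^{\rm out})_k\ge\frac{w_k}{\gamma^2}\Big(\frac{Z_T}{Z_0}\Big)^{1/T}\ge\frac{w_k}{\gamma^3\rho_k}.$$
For any $x^*\ge0$ with $Ax^*\in Q$, it now follows from (3) that
$$\sum_k\frac{w_k}{\tau(x^{\rm out})_k}\tau(x^*)_k\le\gamma^3\sum_k\rho_k\tau(x^*)_k\le\gamma^3\langle p_T,Ax^*\rangle\le\alpha\gamma^5.\qquad\blacksquare$$

## 3. Evaluations on short walks

Let the items be the arcs of a digraph $H$ on $N$ vertices, without parallel arcs. Let the users be the ordered pairs of distinct vertices joined by a walk of at most $h$ arcs. A user's bundles are all such walks, and $a_\pi$ counts arc traversals. Then $|\Pi_k|\le N^h$.

**Lemma 3.** Suppose that $t<T$ and that all entries of $w,p,y$ lie in $[2^{-B},2^B]$. Write $\mathrm{poly}$ for a polynomial in $h,T,B,1/\eta$ and $\log N$.

* An evaluation takes $N^{\omega+\delta}\mathrm{poly}$ time, times a polynomial in the bit length of an input entry.
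* Its outputs are dyadic rationals with $\mathrm{poly}$ bits.
* After storing $N^2\mathrm{poly}$ bits, we can sample $\pi\in\Pi_k$ with probability proportional to $\hat x_\pi$, for any $k$, in expected time $N\,\mathrm{poly}$.

**Proof.** Put $\zeta=\eta/(6hT)$. Define $\tilde p(\pi)$ by adding the prices along $\pi$ one at a time, and rounding the running total up to an integer power of $1+\zeta$ after every addition. Then
$$p(\pi)\le\tilde p(\pi)\le(1+\zeta)^hp(\pi).$$
Define $\tilde y(\pi)$ in the same way. All running totals lie in the set $\Gamma$ consisting of $0$ and the powers of $1+\zeta$ in $[2^{-B},2h2^B]$. This set has size $\mathrm{poly}$.

Form a lifted digraph on $V(H)\times\Gamma\times\Gamma$. A lifted arc follows an arc of $H$ and updates both running totals, provided they stay in $\Gamma$. Let $M$ be its adjacency matrix, and write $\bar u=(u,0,0)$. Every walk of at most $h$ arcs from $u$ has exactly one lift starting at $\bar u$. Hence $M+\dots+M^h$ counts each user's walks according to the value of $(\tilde p(\pi),\tilde y(\pi))$.

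Let $\tilde x$ be given by (1) with rounded walk prices throughout. Its normalizing sums can be read off from these counts. Every ratio $\tilde x_\pi/x_\pi$ lies between $(1+\zeta)^{-hT}$ and $(1+\zeta)^{hT}$.

Define $\hat x_\pi$ by rounding $(1+\zeta)^{hT}\tilde x_\pi$ up to a dyadic rational, with relative error at most $\zeta$. These numbers lie between $2^{-\mathrm{poly}}$ and $2^{\mathrm{poly}}$, so a common denominator with $\mathrm{poly}$ bits suffices. We obtain
$$x\le\hat x\le(1+\zeta)^{2hT+1}x\le\gamma x.$$

The value $\hat x_\pi$ depends only on the two endpoints of the lift of $\pi$. Put it in the corresponding entry of a matrix $W$, and set all other entries to zero. The walk counts and $W$ give $\tau(\hat x)$. The total $\hat x$-load on a lifted arc $(a,a')$ is
$$\sum_{\substack{i,j\ge0\\ i+j<h}}\ \sum_{r,r'}(M^i)_{ra}W_{rr'}(M^j)_{a'r'}
=\Big(\sum_{\substack{i,j\ge0\\ i+j<h}}(M^\top)^i\,W\,(M^\top)^j\Big)_{aa'}.$$
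Summing over the lifts of each arc gives $A\hat x$. After clearing the denominator, the computation uses $\mathrm{poly}$ products of integer matrices of dimension $N\,\mathrm{poly}$, with $\mathrm{poly}$-bit entries.

To sample a walk from $u$ to $u'$, first choose its number of arcs $j$ and its last lifted vertex $r$ above $u'$, with probability proportional to $(M^j)_{\bar ur}W_{\bar ur}$. Then choose a predecessor $r'$ with probability proportional to $(M^{j-1})_{\bar ur'}M_{r'r}$, and continue backward. $\blacksquare$

## 4. An ordering in which flows rarely go backward

Number the vertices $1,\dots,n$. A step from $u$ to $v$ *crosses gap $g$ backward* if $v\le g<u$. A simple path is **$K$-straight** if it crosses every gap backward at most $K$ times. It then crosses each gap at most $2K+1$ times in total, and its subpaths are also $K$-straight.

**Theorem 4.** There is an explicit integer $K=\Lambda^{O(1)}$ for which the following holds. In $n^{2+\delta}L^{O(1)}$ time we can compute a numbering such that, with high probability, for every routable $z$ the vector $z/(1+2\varepsilon)$ is routable on $K$-straight paths.

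For an acyclic digraph, a topological order suffices. For a general digraph $G=(V,E)$, we prove the following statement.

> $(*)$ Every flow with arc loads $f\le c$ can be replaced by a flow on $K$-straight paths with the same throughput and with arc loads at most $f+\varepsilon c$.

For an undirected graph, apply $(*)$ after replacing each edge by two opposite arcs of capacity $c_e$. The load on that edge increases by at most $2\varepsilon c_e$. So $(*)$ implies Theorem 4 in both cases.

### 4.1 A sparse cut or a linked set

Let the vertices of $C\subseteq V$ have weights $\sigma_u\ge0$. Call $C^*\subseteq C$ **$\rho$-linked in $C$** if there are vectors $R_u\in\mathbb R^E_{\ge0}$, for $u\in C^*$, supported on the arcs of $G[C]$, such that
$$\sum_{u\in C^*}\sigma_uR_u\le\rho\, c,\qquad \operatorname{dist}_\ell(u,v)\le\langle R_u+R_v,\ell\rangle\tag{5}$$
for all $u,v\in C^*$ and all arc lengths $\ell\ge0$. The vectors $R_u$ are needed only in the analysis.

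**Lemma 5.** There is $r=O(L^2)$ such that the following holds with $\beta=1/(128r)$. Suppose that all $\sigma_u\in\{0,2,4,8,\dots\}$ and that $0<\Delta:=\sigma(C)\le2n^2U$. Let $\kappa\le L^{O(1)}$ be a positive integer. In time $|C|^{2+\delta}L^{O(1)}$, with failure probability at most $(nU)^{-10}$, we can find one of the following:

* **(a)** a partition $C=C_1\sqcup C_2$ with $\sigma(C_1),\sigma(C_2)\ge\beta\Delta$ and $c(C_2\to C_1)\le\Delta/\kappa$;
* **(b)** a set $C^*$ that is $4r\kappa$-linked in $C$, with $\sigma(C\setminus C^*)\le\Delta/8$.

**Proof.** All matrices are indexed by the vertices of positive weight. Let $\mu=\sigma/\Delta$. We maintain a stochastic matrix $P$ with stationary distribution $\mu$, starting from the identity. Put
$$\psi_u=P(u,\cdot)-\mu,\qquad \Phi=\sum_u\sigma_u\|\psi_u\|_2^2 .$$
Then $\sum_u\sigma_u\psi_u=0$, and initially $\Phi\le\Delta$. We play $r$ rounds.

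*One round.* Choose a uniformly random sign vector $g$, and let $\xi_u=\langle g,\psi_u\rangle$. Let $\nu$ be a weighted median of the $\xi_u$. Split $\sigma=\sigma^-+\sigma^+$ into nonnegative integer vectors of total weight $\Delta/2$ each, supported on $\{\xi\le\nu\}$ and $\{\xi\ge\nu\}$ respectively.

In $G[C]$ with capacities $\kappa c$, compute a maximum flow with supplies $\sigma^-$ and sink capacities $\sigma^+$. Compute another with the roles exchanged.

Suppose one of them, say the first, has value below $(1/2-\beta)\Delta$. A minimum cut with source side $C_2$ satisfies
$$\sigma^-(C_1)+\kappa\,c(C_2\to C_1)+\sigma^+(C_2)<(1/2-\beta)\Delta.$$
This gives outcome (a), and we stop.

Otherwise, decompose both flows into paths. Each path gives a weighted *real link* from its first vertex to its last. In each flow, pair up the leftover supply and sink capacity arbitrarily, using *fake links*. The fake links have total weight at most $2\beta\Delta$.

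Let $F_{uv}$ be the total weight of the links from $u$ to $v$. Both the row sums and the column sums of $F$ equal $\sigma$. Replace $P$ by $MP$, where
$$M=\tfrac12\big(\mathrm{Id}+\operatorname{diag}(\sigma)^{-1}F\big).$$

*The potential decreases.* The new $\psi_u$ is $\sum_v\frac{F_{uv}}{\sigma_u}\frac{\psi_u+\psi_v}2$. By convexity and the parallelogram law, $\Phi$ drops by at least
$$\tfrac14\sum_{u,v}F_{uv}\|\psi_u-\psi_v\|_2^2 .$$
Every link joins opposite sides of $\nu$, and $\sum\sigma_u\xi_u=0$. Hence
$$\sum_{u,v}F_{uv}(\xi_u-\xi_v)^2\ge2\sum_u\sigma_u(\xi_u-\nu)^2\ge2\sum_u\sigma_u\xi_u^2 .$$
By Hoeffding's inequality, except with probability $1/(8n^2)$, all pairs satisfy
$$(\xi_u-\xi_v)^2\le8\ln(2n)\,\|\psi_u-\psi_v\|_2^2 .$$
The variable $\sum\sigma_u\xi_u^2$ has mean $\Phi$ and is at most $n\Phi$. So the exceptional event contributes at most $\Phi/2$ to its mean, and the expected drop is at least $\Phi/(32\ln(2n))$.

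For this analysis, a game that stops early may be continued using only fake links. By Markov's inequality, a suitable $r=O(L^2)$ gives $\Phi\le1/(64\Delta^2)$ except with probability $(nU)^{-10}$. In that case
$$P(u,v)\le\mu_v+\frac1{8\Delta}\le\frac98\mu_v\quad\text{for all }u,v.\tag{6}$$

*The linked set.* Suppose all rounds finish, so that $P=M_r\cdots M_1$. Run a random walk that starts from $\mu$ and takes steps according to $M_r,\dots,M_1$. Each step stays put with probability $1/2$, and otherwise follows an outgoing link chosen by weight.

Call the walk *clean* if it uses no fake link. By stationarity, it fails to be clean with probability at most $r\beta$. Let $C^*$ consist of the vertices $u$ with
$$\Pr[\text{clean}\mid\text{start}=u]\ge\tfrac78\quad\text{and}\quad\Pr[\text{clean}\mid\text{end}=u]\ge\tfrac78 .$$
Markov's inequality gives $\mu(C\setminus C^*)\le16r\beta=1/8$.

Let the random vector $Y\in\mathbb R^E_{\ge0}$ count the arcs on the paths of the real links used by the walk. Define
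$$R_u=2\,\mathbb E[Y\mid\text{start}=u]+2\,\mathbb E[Y\mid\text{end}=u].$$
Each step contributes at most $\kappa c/\Delta$ to $\mathbb EY$. Thus $\sum\sigma_uR_u\le4\Delta\,\mathbb EY\le4r\kappa c$.

For $u,v\in C^*$, put
$$a(x)=\Pr[\text{clean},\ \text{end}=x\mid\text{start}=u],\qquad a'(x)=\Pr[\text{clean},\ \text{start}=x\mid\text{end}=v].$$
Both have total mass at least $7/8$. By (6), both are pointwise at most $\frac98\mu$. Therefore $\sum_x\min(a(x),a'(x))\ge5/8$. A clean walk traces a walk in $G$ of length $\langle Y,\ell\rangle$, so
$$\tfrac58\operatorname{dist}_\ell(u,v)\le\sum_xa(x)\operatorname{dist}_\ell(u,x)+\sum_xa'(x)\operatorname{dist}_\ell(x,v)\le\tfrac12\langle R_u+R_v,\ell\rangle .$$
This proves (5).

*Time.* We never form $P$. The projections and the probabilities defining $C^*$ need $O(r^2)$ matrix–vector products. Since the positive weights are powers of two, all numbers have $L^{O(1)}$ bits. There are at most $2r$ maximum flows and path decompositions. $\blacksquare$

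### 4.2 The numbering

Start with $X_1=E$. While $X_j\neq\emptyset$, perform the following *stage $j$*.

Let $\sigma_u$ be the total capacity of the arcs of $X_j$ with tail $u$. If it is positive, round it up to a number in $\{2,4,8,\dots\}$. Then $\sigma(V)\le2c(X_j)$.

Put $q=\lceil\beta^{-1}\ln(2n^2U)\rceil$ and $\kappa=8q$. Apply Lemma 5 to $V$. Whenever it returns a cut, recurse on both sides, placing $C_1$ before $C_2$.

Each split reduces the weight of a part by a factor of at least $1-\beta$, so splits occur at no more than $q$ depths. The result is an ordered partition $\mathcal P_j$ of $V$, with a linked set $C^*$ in each part $C$. The arcs from later parts to earlier parts have total capacity at most $q\,\sigma(V)/\kappa=\sigma(V)/8$.

For $C\in\mathcal P_j$, define the *group*
$$Y_{j,C}=\{e\in X_j:\operatorname{tail}(e)\in C^*\}.$$
Let $X_{j+1}$ consist of all arcs from later parts to earlier parts, together with the arcs of $X_j$ that lie in no group of stage $j$. Then
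$$c(X_{j+1})\le\sigma(V)/8+\sigma(V)/8\le c(X_j)/2.$$
So there are $O(L)$ stages, and they take $n^{2+\delta}L^{O(1)}$ time in total. With high probability, all $O(nL)$ applications of Lemma 5 succeed. We assume this from now on.

Number the vertices lexicographically by their parts, with the last stage most significant. Break ties arbitrarily.

**Lemma 6.** For every gap $g$, the arcs crossing $g$ backward are covered by $O(L)$ groups.

**Proof.** Let $e=(u,v)$ with $v\le g<u$. Let $i$ be the last stage whose partition separates $u$ from $v$, with $i=0$ if there is none. Then $e\in X_{i+1}$.

Let $j>i$ be the last stage with $e\in X_j$. Since $e\notin X_{j+1}$, we have $e\in Y_{j,C}$, where $C$ is the part containing $u$. The vertices $u$ and $v$ share a part at stage $j$ and at all later stages. Hence every vertex between them, including vertex $g$, lies in $C$. So at each stage only the group whose part contains $g$ is needed. $\blacksquare$

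### 4.3 Proof of $(*)$

**Lemma 7.** For every $\ell\ge0$ with $\langle c,\ell\rangle=1$, there is a positive $\ell'\ge\ell$ with $\langle c,\ell'\rangle\le1+\varepsilon$ such that every $\ell'$-shortest path is $K$-straight.

**Proof.** Let $R^j_u$ be the vectors in (5) from stage $j$. Define a nonnegative linear map $\mathcal R$ on arc lengths by
$$(\mathcal R\ell)_e=\sum_{(j,C):\,e\in Y_{j,C}}\langle R^j_{\operatorname{tail}(e)},\ell\rangle .$$
The parts of each stage are disjoint. So (5) gives $\langle c,\mathcal R\ell\rangle\le\Theta\langle c,\ell\rangle$ for all $\ell\ge0$, where $\Theta=O(Lr\kappa)$.

Put $\theta=\varepsilon/(3\Theta)$ and
$$\ell^0_e=\ell_e+\frac{\varepsilon}{3c(E)},\qquad \ell'=\sum_{i\ge0}(\theta\mathcal R)^i\ell^0 .$$
The series converges, and
$$\langle c,\ell'\rangle\le\frac{1+\varepsilon/3}{1-\varepsilon/3}\le1+\varepsilon,\qquad \ell'=\ell^0+\theta\mathcal R\ell' .$$
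All entries of $\ell'$ lie in $[\varepsilon/(3c(E)),\,2]$. This range is covered by $O(\log(nU/\varepsilon))$ intervals of the form $[a,2a)$.

Fix an $\ell'$-shortest path, a group, and one such interval. Let $e_1,\dots,e_s$ be the arcs of the path, in order, that lie in the group and have length in the interval. The subpath from $\operatorname{tail}(e_1)$ to $\operatorname{tail}(e_s)$ is a shortest path and contains $e_1,\dots,e_{s-1}$. By (5),
$$(s-1)a\le(\mathcal R\ell')_{e_1}+(\mathcal R\ell')_{e_s}\le\frac{\ell'_{e_1}+\ell'_{e_s}}\theta\le\frac{4a}\theta .$$
Thus $s\le1+4/\theta$. By Lemma 6, the path is $K$-straight for
$$K=O\big(L\,\theta^{-1}\log(nU/\varepsilon)\big)=\Lambda^{O(1)}.\qquad\blacksquare$$

Now take a flow with throughput $z$ and loads $f\le c$. Let $\mathcal F$ be the set of vectors that dominate the load of some flow on $K$-straight paths with throughput $z$. This set is closed, convex and upward closed. It is nonempty by Lemma 7.

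Suppose $f+\varepsilon c\notin\mathcal F$. Then some $\ell\ge0$ with $\langle c,\ell\rangle=1$ satisfies
$$\langle f+\varepsilon c,\ell\rangle<\min_{f'\in\mathcal F}\langle f',\ell\rangle .$$
Take $\ell'$ from Lemma 7, and route $z$ along $\ell'$-shortest paths. The resulting load $f'$ lies in $\mathcal F$, and
$$\langle f',\ell\rangle\le\langle f',\ell'\rangle\le\langle f,\ell'\rangle\le\langle f,\ell\rangle+\langle c,\ell'-\ell\rangle\le\langle f+\varepsilon c,\ell\rangle .$$
This contradiction proves $(*)$, and hence Theorem 4. $\blacksquare$

## 5. Proof of Theorem 1

Apply Theorem 4 with accuracy $\varepsilon/8$, obtaining a numbering and $K\ge1$. Choose the remaining parameters in this order:
$$\eta^{-1}=\lceil20(\log_2n+2)/\varepsilon\rceil,\qquad \gamma=1+\eta,\qquad S=\lceil\log_\gamma(2n^2)\rceil,$$
$$\lambda=6KS\lceil\log_\gamma n\rceil,\qquad b=\lceil\lambda^{1/\delta}\rceil,\qquad h=6Kb,$$
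$$T=h\lceil\log_\gamma n\rceil,\qquad D=\lceil\log_bn\rceil .$$
All of these are at most $\Lambda^{O(1)}$. They satisfy
$$ST=\lambda b\le b^{1+\delta},\qquad h\le b^{1+\delta},\qquad b^D\le nb,\qquad\gamma^{5(D+1)}\le e^{\varepsilon/4}.\tag{7}$$

### 5.1 The recursion

For $0\le j\le D$, the *level-$j$ intervals* are obtained by cutting $\{1,\dots,n\}$ into consecutive pieces of size $b^j$, the last possibly shorter. An interval of level $j\ge1$ has at most $b$ children of level $j-1$.

For every interval $J$, we define a set $I_J$ of ordered pairs and a packing set $Q_J\subseteq\mathbb R^{I_J}_{\ge0}$. At level $0$, $I_J$ is empty. At higher levels, let $H_J$ be the digraph on $J$ with two kinds of arcs:

* *crossing arcs*, which are the edges of $G[J]$ between different children, taken in both directions if $G$ is undirected;
* the pairs in $I_{J'}$, for each child $J'$.

Let $Q_J^{\rm cross}$ be the set of loads on crossing arcs that respect the capacities, and put
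$$\widetilde Q_J=Q_J^{\rm cross}\times\prod_{J'}Q_{J'} .$$
Let $I_J$ be the set of pairs of distinct vertices joined by a walk of at most $h$ arcs in $H_J$. It is found by matrix powering. Let $Q_J$ be the composite set obtained from $\widetilde Q_J$ with these walks as bundles.

**Lemma 8.** Every vector in $Q_J$ is routable in $G[J]$. Conversely, every vector routable in $G[J]$ on $K$-straight paths is supported on $I_J$ and lies in $Q_J$.

**Proof.** We use induction on the level.

For the first claim, take a flow in $H_J$ whose load lies in $\widetilde Q_J$. Its load on $I_{J'}$ is routable inside $G[J']$. Replace each use of a pair in $I_{J'}$ by that pair's flow in $G[J']$, normalized to one unit. Different children and the crossing arcs use disjoint edges, so the result is feasible.

For the second claim, note that every crossing arc crosses one of the at most $b-1$ gaps between children. A $K$-straight path therefore has at most $(b-1)(2K+1)$ crossing arcs. It splits into these arcs and nontrivial subpaths inside children, giving at most
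$$2(b-1)(2K+1)+1\le h$$
pieces. The subpaths inside a child $J'$ form a feasible flow on $K$-straight paths. By induction, their throughput lies in $Q_{J'}$. Replacing each subpath by its pair of endpoints gives the required flow in $H_J$. $\blacksquare$

The set $Q_J^{\rm cross}$ has a $1$-oracle. For a directed edge, return its capacity. For an undirected edge, divide the capacity between its two directions in proportion to their budgets.

By Lemma 2 and induction, every level-$j$ set $Q_J$ has a $\gamma^{5j}$-oracle. One invocation calls each child $ST$ times and makes $(S+1)T$ evaluations, using Lemma 3. Children with $I_{J'}=\emptyset$ are skipped.

### 5.2 Precision and running time

Every budget passed to a child is a multiple of $\eta/|I|$ in $[\eta/n^2,2]$, where $I$ is the parent's item set. Normalized budgets are therefore at least $\eta/(2n^2)$.

Every coordinate of an oracle answer is at most $nU$, by Lemma 8. So every price is at least $\eta/(n^3U)$.

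Capacities are at least $1$, and bundles have at most $h$ arcs. By convexity and induction, $Q_J$ and $\widetilde Q_J$ at level $j$ contain $h^{-j}$ times each unit vector. The prices $y$ computed in Step 1 satisfy $\|y\|_Q\le\alpha\gamma^2\le4$, so every price is at most $4h^D$.

Lemma 3 therefore applies with the same $B=\Lambda^{O(1)}$ at all levels. Each oracle answer is either a scaled sum of $T$ evaluation outputs or is given by the explicit rule for crossing arcs. Each price is an average of at most $ST$ quotients of a budget by an answer. Hence all numbers have $\Lambda^{O(1)}$ bits, with an exponent independent of the level.

By (7), one invocation at level $D$ causes at most $(STb)^{D-j}\le b^{(2+\delta)(D-j)}$ invocations at level $j$. Each of these costs $b^{j(\omega+\delta)}\Lambda^{O(1)}$, excluding its recursive calls. Since $\omega\ge2$, the total time is
$$\sum_{j=1}^Db^{(2+\delta)(D-j)}\,b^{j(\omega+\delta)}\Lambda^{O(1)}\le D\,b^{D(\omega+\delta)}\Lambda^{O(1)}=n^{\omega+\delta}\Lambda^{O(1)} .$$

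### 5.3 The three objectives

By Theorem 4 and Lemma 8, every vector in $Q_V$ is routable, and every routable vector lies in $(1+\varepsilon/4)Q_V$. In particular, $I_V$ is exactly the set of pairs joined by a path. A commodity outside $I_V$ makes the concurrent flow zero, and can be deleted for maximum multicommodity flow.

Apply Lemma 2 once more, with $Q=Q_V$. Writing $\mathbf e_{st}$ for unit vectors, use the following users and bundles.

1. For concurrent flow, use one user with the single bundle $\sum d_{st}\mathbf e_{st}$.
2. For maximum multicommodity flow, use one user with the bundles $\mathbf e_{st}/d_{st}$.
3. For proportional fairness, use one user per commodity, with bundle $\mathbf e_{st}$ and budget proportional to $d_{st}$.

These bundles have $O(n^2)$ nonzero entries in total. So an evaluation takes $n^2\Lambda^{O(1)}$ time, by direct summation with rounding. Output $z=Ax^{\rm out}\in Q_V$.

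In the first two cases, the composite set is the interval from $0$ to the optimum over $Q_V$. For an interval, the $\alpha$-oracle guarantee says exactly that the answer is within a factor $\alpha$ of the maximum. In the third case, the oracle guarantee is the fairness inequality over $Q_V$. By (7), the total loss in each case is at most
$$\gamma^{5(D+1)}(1+\varepsilon/4)\le e^{\varepsilon/2}\le1+\varepsilon .$$

### 5.4 The flow

Store all oracle answers and the sampling data of Lemma 3. The total size is
$$\sum_jb^{(2+\delta)(D-j)}\,b^{2j}\Lambda^{O(1)}=n^{2+\delta}\Lambda^{O(1)} .$$

To sample a route for a pair from an invocation at $J$, draw one of its walks $\pi$ in $H_J$ with probability proportional to $x^{\rm out}_\pi$. This is done by first drawing $t$ in proportion to the pair's throughput in $\hat x^t$, and then using Lemma 3.

Keep the crossing arcs of $\pi$. For each other arc $i$, choose one of the $ST$ child calls with probability proportional to coordinate $i$ of its answer, and sample recursively from that call. In the final composition of Section 5.3, choose a call to the oracle for $Q_V$ by the same rule.

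By (2), the total amount of item $i$ assigned to a call is at most $1/(ST)$ times that call's answer. By induction, the load inside each child is bounded by an average of feasible loads. The crossing arcs are feasible by (2) as well. So the sampler defines a feasible flow with throughput $z$.

The expected sampling time is
$$\sum_jh^{D-j}b^j\Lambda^{O(1)}\le D\,h^D\Lambda^{O(1)}=n^{1+\delta}\Lambda^{O(1)} .$$
This completes the proof of Theorem 1. $\blacksquare$

## 6. High accuracy in undirected graphs

Chen and Ye asked whether undirected multicommodity flow can be solved to high accuracy faster than general linear programs, and answered positively for their relaxation.

Ding, Kyng and Zhang [DKZ] give a nearly-linear-time reduction from linear programs with polynomially bounded entries and solution radius to *directed* two-commodity flow with prescribed demands. Their reduction loses only a polynomial factor in accuracy. The next observation transfers this hardness to undirected concurrent flow. It uses the classical conversion of flows to transportation problems (compare [DO]).

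**Proposition 9.** A directed two-commodity instance of total capacity $C$ can be converted in linear time to an undirected three-commodity instance with $O(m+n)$ edges and the following properties.

* If the directed instance is feasible, so is the undirected one.
* Any feasible undirected flow routing a $1-\varepsilon$ fraction of every demand yields a capacity-respecting directed flow whose total conservation error is at most $15\varepsilon C$.

**Proof.** Let $b_1(v),b_2(v)$ be the required net inflows at $v$, and put
$$b_3(v)=c(\mathrm{in}(v))-c(\mathrm{out}(v))-b_1(v)-b_2(v).$$
Build a graph with four layers: $\{s_1,s_2,s_3\}$, $E$, $V$ and $\{t_1,t_2,t_3\}$.

For each arc $e=(u,v)$, join $e$ to every $s_i$ with capacity $c_e$, to $v$ with capacity $c_e$, and to $u$ with capacity $2c_e$. Join each $v$ to $t_i$ with capacity $c(\mathrm{out}(v))+b_i(v)$. (If this is negative, the directed instance is infeasible.) Each pair $(s_i,t_i)$ has demand $C$. Each of the three edge layers has total capacity $3C$.

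Given directed flows $x^1,x^2$, put $x^3=c-x^1-x^2$. Send $x^i_e$ along $s_i,e,v,t_i$ and $c_e-x^i_e$ along $s_i,e,u,t_i$. This meets all demands and capacities.

Conversely, consider a flow routing $(1-\varepsilon)C$ for each pair. Every $s_i$–$t_i$ path has three edges or at least five, and the total capacity is $9C$. So at most $4.5\varepsilon C$ flow uses paths with more than three edges. Discard it. The first and last edge layers then each have at most $7.5\varepsilon C$ unused capacity.

Let $x^i_e$ be the remaining flow of commodity $i$ from $e$ to its head. Then $x^1_e+x^2_e\le c_e$. The conservation error of $x^i$ at $v$ equals the unused capacity on the edges $s_ie$ with $e\in\mathrm{out}(v)$, minus the unused capacity on $vt_i$. Summing absolute values gives at most $15\varepsilon C$. $\blacksquare$
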